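\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}\newcommand{\EE}{\mathbb E}\newcommand{\cN}{\mathcal N}
\newcommand{\poly}{\operatorname{poly}}\newcommand{\SO}{\mathrm{SO}}

\title{Computation under group actions:\\ statistical-to-computational gaps in orbit recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In orbit recovery, an unknown vector in $\RR^p$ is observed after being moved by a random element of a compact group and corrupted by Gaussian noise of variance $\sigma^2$. When three moments determine the orbit stably, $\poly(p)\,\sigma^6$ samples suffice. We show that, unless $\mathsf{NP}=\mathsf{RP}$, no algorithm running in time $\poly(p,\sigma)$ recovers all such signals. If the shortest vector problem for lattices is hard to approximate within polynomial factors, the same is true for multi-reference alignment and for cryo-electron microscopy, even if the output need only correlate with the signal. For multi-reference alignment we also find the trade-off between samples and time: under a subexponential form of the assumption, the best running time with $p^d$ samples at $\sigma=p$ is $\exp(p^{\Theta(1/d)})$.

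For random signals and a fixed compact connected group we prove a dichotomy. If the group is semisimple, polynomial time and polynomially many samples suffice in every representation. If it is not, the gap persists. As a by-product, properly learning a mixture of Gaussians with identity covariance is $\mathsf{NP}$-hard, however many components the hypothesis may use.
\end{abstract}

\section{Introduction}

Suppose that a compact group $G$ acts orthogonally on $V=\RR^p$, and that a signal $\theta\in V$ is seen only through independent samples
\begin{equation}\label{eq:model}
y=\Pi(g\cdot\theta)+\xi,\qquad g\sim\mathrm{Haar}(G),\quad \xi\sim\cN(0,\sigma^2I).
\end{equation}
Here $\Pi$ is a known linear map, equal to the identity unless we say otherwise. \emph{Orbit recovery} is the task of estimating the orbit of $\theta$. Its two main examples are multi-reference alignment (MRA), where $\ZZ/p$ shifts the coordinates cyclically, and cryo-electron microscopy (cryo-EM), where $\SO(3)$ rotates a molecule and $\Pi$ takes a tomographic image.

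Bandeira, Blum-Smith, Kileel, Niles-Weed, Perry and Wein \cite{source} determined the statistical cost of this task. As $\sigma\to\infty$, the number of samples needed grows like $\sigma^{2d}$, where $d$ is the number of moments required to identify the orbit. In most examples of interest $d=3$. Their estimator solves a system of polynomial equations, and they left two computational problems open \cite[Section~5, items 3 and 4]{source}. Is there a polynomial-time method for general orbit recovery? Or does orbit recovery have statistical-to-computational gaps? Both come down to the following.

\begin{question}[informal]\label{q}
If three moments, estimated from $\poly(p)\,\sigma^6$ samples, determine the orbit of $\theta$, can the orbit be found in time $\poly(p,\sigma)$?
\end{question}

The algorithm in this question may use any polynomial number of samples, and hence any constant number of moments. It is therefore not enough to show that the cubic moment equations are hard to solve. We must also show that higher moments do not help.

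\subsection{Main results}

The answer to Question~\ref{q} is negative under standard worst-case assumptions. Formal statements are in Section~\ref{sec:results}.

\begin{itemize}
\item \textbf{General groups}: a positive answer would imply $\mathsf{NP}=\mathsf{RP}$ (Theorem~\ref{thm:np}).
\item \textbf{MRA and cryo-EM}: a positive answer for either problem would give a polynomial-time algorithm approximating the shortest vector problem within a polynomial factor (Theorem~\ref{thm:lattice}).
\item \textbf{Samples versus time}: for MRA we give an algorithm that matches the lower bound up to the constant in $\exp(p^{\Theta(1/d)})$ (Corollary~\ref{cor:tradeoff}).
\item \textbf{Random signals}: under the lattice assumption, a compact connected group has no gap for random signals if and only if it is semisimple (Theorem~\ref{thm:dichotomy}). The algorithm for semisimple groups is unconditional and applies to all representations.
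\end{itemize}

The lower bounds have a common plan. We encode the solution of a hard problem in a signal so that \textbf{(a)} three moments determine the solution, and \textbf{(b)} all moments up to a prescribed order $d$ can be computed from the instance \emph{without solving it}. At high noise, (b) lets us manufacture $\sigma^d$ samples. By (a), a recovery algorithm run on them must reveal the solution.

The same plan applies beyond group actions. We use it to show that properly learning mixtures of identity-covariance Gaussians is $\mathsf{NP}$-hard (Theorem~\ref{thm:gmm}).

\subsection{Relation to prior art in orbit recovery}

Efficient algorithms are known under nondegeneracy conditions. For MRA, tensor decomposition \cite{PWB} and frequency marching \cite{BBM} succeed when no Fourier coefficient is small. Moment methods for generic signals have since been given for functions on spherical shells \cite{BEKK}, for dihedral and projected MRA \cite{WW}, and for cryo-EM \cite{BBE}. Our hard signals have many vanishing coefficients, so they lie outside the scope of these results. What we show is that such conditions cannot be replaced by the condition that the problem be statistically easy.

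Moitra and Wein \cite{MW} treated random signals in heterogeneous MRA on the circle. Liu and Moitra \cite{LM} gave a quasipolynomial algorithm for $\SO(3)$ acting on band-limited functions on several shells. They allow smoothed signals, a more general class than our random ones. Our algorithm is polynomial and covers every representation of every semisimple group.

On the side of hardness, approximate alignment of adversarial data is hard under the unique games conjecture \cite{BCSZ}, but such data need not come from \eqref{eq:model}. A gap for heterogeneous MRA is suggested by experiments \cite{BBLS} and by low-degree lower bounds for tensor decomposition \cite{Wein}. We know of no earlier reduction from a standard assumption that establishes a gap for samples drawn from \eqref{eq:model}.

\subsection{Relation to cryptography and learning theory}

Property (b) is a form of zero knowledge, close in spirit to circuits that are secure against probing \cite{ISW}. Our construction for finite groups combines the $\mathsf{NP}$-hardness of equations over nonabelian groups \cite{GR} with a two-dimensional version of Kilian's randomization of group products \cite{Kilian}. The construction for MRA starts from Regev's learning with errors (LWE) problem \cite{Regev}, and uses the binary decomposition familiar from lattice cryptography \cite{MP}.

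LWE is known to imply hardness of learning Gaussian mixtures \cite{BRST,GVV}, but the components of those mixtures are far from spherical. For spherical components, maximizing the likelihood of adversarial data is $\mathsf{NP}$-hard \cite{TD}. Given true samples, Diakonikolas and Kane obtained proper learning in quasipolynomial time \cite{DK20}, and improper learning in polynomial time when the means are bounded \cite{DK24}. Theorem~\ref{thm:gmm} shows that the first of these running times cannot be made polynomial, even for bounded means.

\subsubsection*{Organization of the paper}
Section~\ref{sec:results} states the problem and the results, and Section~\ref{sec:open} lists open questions. The lower bounds are proved in Section~\ref{sec:hard} and the algorithms are analyzed in Section~\ref{sec:alg}.

\section{Stable signals and efficient recovery}\label{sec:results}

\subsection{Problem statement}

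We assume $p\ge2$, $\|\theta\|=1$, $\|\Pi\|\le1$ and $\sigma\ge1$. Put
\[
T_j(\theta)=\EE_g\big[(\Pi(g\cdot\theta))^{\otimes j}\big],\qquad
\Delta(\theta,\theta')=\max_{j\le3}\|T_j(\theta)-T_j(\theta')\|,\qquad
d_G(\theta,\theta')=\min_g\|\theta-g\cdot\theta'\|,
\]
where tensors carry the Euclidean norm. Each entry of $T_j(\theta)$ has an explicit unbiased estimator of variance $O_j(\sigma^{2j}/n)$ from $n$ samples \cite[Section~6.1]{source}. Hence $O_d(p^d\sigma^{2d}/\gamma^2)$ samples give $T_1,\dots,T_d$ within $\gamma$, with probability $0.99$. When $\Pi$ is the identity, the value $f(\theta)=\EE_gf(g\cdot\theta)$ of an invariant polynomial of degree at most $d$ is a linear function of these tensors.

\begin{definition}[stable signal]
A unit vector $\theta$ is \emph{stable} if
\[
d_G(\theta,\theta')\le p^{a}\,\Delta(\theta,\theta')^{1/a}\qquad\text{for every }\theta'\in V\text{ with }\|\theta'\|\le1 .
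\]
Here $a$ is a sufficiently large absolute constant, fixed throughout.
\end{definition}

A stable signal is statistically easy. With $(p/\varepsilon)^{O(1)}\sigma^6$ samples, any vector in the unit ball that best fits the three estimated moments is within $\varepsilon$ of the orbit. This estimator needs no other information about $\theta$.

We say that a unit vector $\hat\theta$ \emph{weakly recovers} $\theta$ if $\max_g\langle\hat\theta,g\cdot\theta\rangle\ge1/10$.

For cryo-EM we use the shell model of \cite[Section~4.5]{source}. A molecule is a tuple of real functions on $S^2$, called shells, each a sum of spherical harmonics of degrees $1,\dots,L$. (The convention of \cite{source} differs by a factor $i$ in odd degrees, which is an isometry on both signals and images.) Shells carry the $L^2$ norm of the uniform probability measure. The map $\Pi$ restricts each shell to the equator, and is scaled by a factor polynomial in $L$ so that $\|\Pi\|\le1$. Images do not reveal handedness, so in this model distances and correlations are taken over $\mathrm O(3)$.

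Algorithms may be randomized and read samples to finite precision. We suppress the routine rounding of real numbers.

\subsection{Hardness results}

\begin{theorem}[finite groups]\label{thm:np}
Suppose that an algorithm, given generators of a permutation group $G$ acting on $\RR^p$ and samples from any stable signal, runs in time $\poly(p,\sigma)$ and returns $\hat\theta$ with $d_G(\hat\theta,\theta)\le1/p$ with probability at least $1/2$. Then $\mathsf{NP}=\mathsf{RP}$. This holds even if $G$ is always a direct power of $S_3$.
\end{theorem}

\begin{theorem}[Gaussian mixtures]\label{thm:gmm}
Suppose that an algorithm, given samples from any mixture of at most $k$ Gaussians in $\RR^p$ with identity covariance, runs in time $\poly(k,p,1/\varepsilon)$. Suppose that with probability at least $1/2$ it returns a mixture of identity-covariance Gaussians, with any number of components, within total variation distance $\varepsilon$ of the input law. Then $\mathsf{NP}=\mathsf{RP}$.
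\end{theorem}

The problem $\mathrm{GapSVP}_\gamma$ asks, given a lattice in $\RR^r$, to decide whether its shortest nonzero vector has length at most $1$ or more than $\gamma$. For polynomial $\gamma$, the best known algorithms take time exponential in $r$. We consider two assumptions.
\begin{itemize}
\item[\textbf{(L)}] For every $c$, $\mathrm{GapSVP}_{r^c}$ has no randomized polynomial-time algorithm.
\item[\textbf{(L$'$)}] There is $\eta>0$ such that, for every $c$, $\mathrm{GapSVP}_{r^c}$ has no randomized algorithm running in time $O(2^{r^\eta})$.
\end{itemize}

\begin{theorem}[MRA and cryo-EM]\label{thm:lattice}
Consider either MRA or cryo-EM, and fix an integer $d\ge3$. Suppose that at noise level $\sigma=p$ some algorithm weakly recovers every stable signal with probability at least $1/2$, using $p^d$ samples and time $t(p)$, where $t$ is nondecreasing. Then $\mathrm{GapSVP}_\gamma$ with $\gamma=r^{O(d^2)}$ can be solved in randomized time $r^{O(d^2)}\,t(r^{O(d)})^{O(1)}$.

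In particular, under \textup{(L)} no algorithm weakly recovers all stable signals in time $\poly(p,\sigma)$.
\end{theorem}

\subsection{Algorithmic results}

\begin{proposition}\label{prop:upper}
Fix $d\ge2$ and let $0<\varepsilon<1/2$. In MRA, every stable signal can be recovered within $\varepsilon$, with probability $0.99$, from $n=O_d\big((p/\varepsilon)^{O(d)}\sigma^{4d}\big)$ samples in time $n\,(p/\varepsilon)^{O(d\,p^{1/d})}$.
\end{proposition}

Together with Theorem~\ref{thm:lattice}, this gives the following.

\begin{corollary}[samples versus time]\label{cor:tradeoff}
Assume \textup{(L$'$)}. There are constants $c,C>0$ such that, for every sufficiently large fixed $d$, weak recovery of all stable MRA signals from $p^d$ samples at $\sigma=p$ is possible in time $O(\exp(p^{C/d}))$ and impossible in time $O(\exp(p^{c/d}))$.
\end{corollary}

We next fix the group and let the signal be random. The input includes the representation, given by the matrices of a basis of the Lie algebra.

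\begin{theorem}[random signals]\label{thm:dichotomy}
Fix a compact connected Lie group $G$, and let $\theta$ be uniform on the unit sphere of $V$.
\begin{enumerate}
\item[(a)] If $G$ is semisimple, there are constants $C,d$ and an algorithm with the following property. For every representation $V=\RR^p$ and every $0<\varepsilon<1/2$, it returns $\hat\theta$ with $d_G(\hat\theta,\theta)\le\varepsilon$ using $(p/\varepsilon)^C\sigma^{2d}$ samples and arithmetic operations. It succeeds with probability at least $0.9$ over $\theta$ and the samples.
\item[(b)] If $G$ is not semisimple and \textup{(L)} holds, no algorithm achieves this in time $\poly(p,\sigma,1/\varepsilon)$. This remains so for representations that factor through a circle with weights at most $p$, and in which $\theta$ is stable with probability at least $0.99$.
\end{enumerate}
\end{theorem}

For $G=\SO(3)$, part (a) covers $S^2$ registration and unprojected cryo-EM with any set of frequencies and any number of shells.

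\section{Open questions}\label{sec:open}
\begin{enumerate}
\item Our reductions choose the support of the spectrum. They do not address the conjectured gap for heterogeneous MRA with more than $\sqrt p$ independent Gaussian signals \cite{source,BBLS}.
\item Can the gap for cryo-EM be based on $\mathsf{NP}\ne\mathsf{RP}$? Does it occur with a bounded number of shells?
\item The exponent $d$ in Theorem~\ref{thm:dichotomy}(a) is not the statistically optimal one. For which representations can the optimal exponent be reached in polynomial time?
\end{enumerate}

\section{Proofs for Section~\ref{sec:results}: hardness results}\label{sec:hard}

When proving that a signal $\theta$ is stable, we fix a competitor $\theta'$ and write $x\approx x'$ if $x-x'$ has size at most $p^C\Delta(\theta,\theta')^{1/C}$ for an absolute constant $C$. Since $d_G\le2$, we may assume that $\Delta(\theta,\theta')$ is smaller than any fixed negative power of $p$. We may therefore divide by quantities of size at least $p^{-O(1)}$.

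\subsection{Manufacturing samples from moments}

The next lemma is an algorithmic form of the moment-matching bound of \cite{BNR,source}.

\begin{lemma}\label{lem:simulate}
Fix $d$. Let $\mu$ be a probability measure on the unit ball of $\RR^q$, with moment tensors $T_j$. Given tensors $\tilde T_j$ with $\|\tilde T_j-T_j\|\le\sigma^{-d-1}$ for $1\le j\le d$, one can sample in time $\poly(q^d,\sigma)$ from a law within total variation distance $O_d(\sigma^{-d-1})$ of $\mu*\cN(0,\sigma^2I)$. In particular, $\sigma^d$ samples can be simulated with total error $O_d(1/\sigma)$.
\end{lemma}

\begin{proof}
Let $Q=\cN(0,\sigma^2I)$ and let $H_j$ be the Hermite tensors. The density of $\mu*Q$ with respect to $Q$ is
\[
\Lambda(y)=\EE_{x\sim\mu}\exp\Big(\frac{\langle x,y\rangle}{\sigma^2}-\frac{\|x\|^2}{2\sigma^2}\Big)
=1+\sum_{j\ge1}\frac{\langle T_j,H_j(y/\sigma)\rangle}{\sigma^j\,j!}.
\]
The terms are orthogonal in $L^2(Q)$, and the $j$th has squared norm $\sigma^{-2j}\|T_j\|^2/j!$. Let $\tilde\Lambda$ be the sum up to $j=d$, with $\tilde T_j$ in place of $T_j$. Since $\|T_j\|\le1$, we have $\|\Lambda-\tilde\Lambda\|_{L^2(Q)}=O(\sigma^{-d-1})$.

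Let $\Lambda^*$ be $\tilde\Lambda$ clipped to $[0,2]$. Convexity and a Gaussian tail bound give $\EE_Q(\Lambda-2)_+=O(e^{-c\sigma^2})$. Clipping is $1$-Lipschitz, so $\|\Lambda-\Lambda^*\|_{L^1(Q)}=O_d(\sigma^{-d-1})$. Now draw $y\sim Q$, accept it with probability $\Lambda^*(y)/2$, and output $0$ after $\lceil\sigma\rceil$ rejections.
\end{proof}

This procedure is defined for arbitrary input tensors, whether or not they are close to the moments of a measure.

\subsection{Finite groups}\label{sec:finite}

\paragraph{From circuits to equations.}
Satisfiability of a Boolean circuit can be written as a system of linear equations modulo $3$ in $\{0,1\}$-valued unknowns, with the same number of solutions. A negation is the equation $x+x'=1$. A gate $z=xy$ is the pair
\[
x+y=s+2z,\qquad s+z+u=1,
\]
with new unknowns $s,u$. The output is set equal to $1$.

Let $t$ be a transposition and $c$ a $3$-cycle in $S_3$. The equation $Xt=tX$ says that $X=t^x$ with $x\in\{0,1\}$, and then $XcX^{-1}c^{-1}=c^x$. Each linear equation modulo $3$ thus becomes an equation between a product of such commutators and a power of $c$. We obtain a system over $S_3$, with constants $t,c$, whose solutions correspond bijectively to the satisfying assignments.

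\paragraph{From equations to labellings.}
Take a wedge of circles, one for each unknown and one for each of $t$ and $c$, and attach a disc along each equation. Triangulate the result to get a $2$-dimensional simplicial complex $K_0$ of polynomial size, in which the two circles $t,c$ form a subcomplex $Y$. Given $d$, let $K$ be the $j$th barycentric subdivision of $K_0$, where $d\,(2/3)^j<1/3$. Label the oriented edges of $K$ inside $Y$ by elements of $S_3$ whose products around the two circles, from the wedge point, are $t$ and $c$.

Call a labelling $(x_{uv})$ of all oriented edges of $K$ \emph{admissible} if it extends the labelling of $Y$, satisfies $x_{vu}=x_{uv}^{-1}$, and has product $1$ around every triangle. The product along an edge path then depends only on the homotopy class of the path.

Let $G$ be the group of maps $u\mapsto g_u\in S_3$ on the vertices of $K$ with $g_u=1$ on $Y$. It acts by $x_{uv}\mapsto g_ux_{uv}g_v^{-1}$. Extend a spanning tree of $Y$ to one of $K$. Each orbit contains exactly one labelling that is trivial on the added tree edges. Hence orbits of admissible labellings correspond to homomorphisms $\pi_1(K)\to S_3$ with the prescribed values on the circles $t,c$, that is, to solutions of the system. The solution is read off by multiplying labels around the circles.

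Orient each of the $N$ edges of $K$, and let $V=(\RR^{S_3})^N$, so that $p=6N$ and $G$ permutes the coordinates. The \emph{vector of a labelling} has, in the block of each edge, $N^{-1/2}$ times the indicator of its label.

\begin{lemma}\label{lem:finite}
Let $\theta$ be the vector of an admissible labelling.
\begin{enumerate}
\item[(a)] There are $p^{O(1)}$ invariant polynomials $f_l$ of degree at most $3$, with coefficients of size $p^{O(1)}$, which vanish at $\theta$ and have the following property. If $\max_l|f_l(v)|\le\delta$ and $\delta$ is below an absolute constant, then choosing the largest coordinate in each block of $v$ gives an admissible labelling, whose vector is within $O(\sqrt\delta)$ of $v$.
\item[(b)] For fixed $d$, the tensors $T_1(\theta),\dots,T_d(\theta)$ can be computed from the circuit in polynomial time.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $w=\sqrt N\,v$. For each edge $e$ take $\sum_xw_e(x)^2-1$ and $\sum_xw_e(x)^3-1$. If both are at most $\delta$ in size, then
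\[
\max_xw_e(x)\ge\frac{\sum_xw_e(x)^3}{\sum_xw_e(x)^2}\ge1-O(\delta),
\]
so $w_e$ is within $O(\sqrt\delta)$ of an indicator. For each edge of $Y$, with label $x$, take $w_e(x)-1$. For each triangle with cyclically oriented edges $e,e',e''$, take $\sum_{xx'x''=1}w_e(x)w_{e'}(x')w_{e''}(x'')-1$, where reversing an edge inverts the argument. These polynomials are invariant, and they force the rounded labelling to be admissible.

(b) It suffices to compute the joint law of the labels $g_ux_{uv}g_v^{-1}$ on any set of at most $d$ edges. Different connected components of this set are independent, so assume it is connected.

The barycentric coordinates of $K_0$ vary by at most $(2/3)^j$ on each simplex of $K$, and at every point one of them is at least $1/3$. Our set therefore lies in the open star of a vertex of $K_0$. This star is contractible, and its intersection with $Y$ is empty or connected.

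Choose a vertex $o$ of the set, in $Y$ if possible. Let $\gamma_u$ be the product of the labels along a path from $u$ to $o$ inside the star. It does not depend on the path, and $x_{uv}=\gamma_u\gamma_v^{-1}$. The random labels are therefore $(g_u\gamma_u)(g_v\gamma_v)^{-1}$. For $u\in Y$, the element $g_u\gamma_u=\gamma_u$ can be computed along a path in $Y$. For $u\notin Y$, the elements $g_u\gamma_u$ are independent and uniform. This description does not involve the solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Choose $d$ so that the algorithm runs in time $p^d$ when $\sigma=p$. Apply the construction to a circuit with exactly one satisfying assignment. The admissible labellings form a single orbit, so $\theta$ is stable by Lemma~\ref{lem:finite}(a). By Lemmas~\ref{lem:finite}(b) and~\ref{lem:simulate}, we can simulate the samples in polynomial time with error $o(1)$. Rounding the output of the algorithm gives an admissible labelling, and hence the assignment, with probability $1/2-o(1)$. By the Valiant--Vazirani theorem \cite{VV}, a randomized polynomial-time algorithm for uniquely satisfiable circuits implies $\mathsf{NP}=\mathsf{RP}$.
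\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gmm}]
Apply the construction to a satisfiable circuit, with $d$ to be chosen. Put $k=\sigma=(p+1)^d$. By Carath\'eodory's theorem, some probability measure $\mu$ on at most $k$ points of the orbit of $\theta$ has moments $T_1(\theta),\dots,T_d(\theta)$. Without knowing $\mu$, we can simulate $k^d$ samples from $\mu*Q$, where $Q=\cN(0,\sigma^2I)$. After scaling by $1/\sigma$ this is a valid input for the learner. Suppose that its output, scaled back, is $\nu*Q$ and is $\varepsilon$-close to $\mu*Q$.

Let $F=\sum_lf_l^2$, let $\tau^2=2p\sigma^2$, and put
\[
w(x)=\exp\Big(-\frac{\|x\|^2}{2\tau^2}\Big),\qquad
w_0(y)=\Big(\frac{\tau^2}{\tau^2-\sigma^2}\Big)^{p/2}\exp\Big(-\frac{\|y\|^2}{2(\tau^2-\sigma^2)}\Big).
\]
Then $w=w_0*Q$, and the partial derivatives of $w_0$ of orders $0,\dots,6$ are bounded by an absolute constant. Since $\deg F\le6$, we can write $Fw=\mathcal Dw$, where $\mathcal D$ is a differential operator of order at most $6$ with constant coefficients of size $(p\tau)^{O(1)}$. Thus $Fw=(\mathcal Dw_0)*Q$, and $\|\mathcal Dw_0\|_\infty\le k^{C_0}$ for a constant $C_0$ that does not depend on $d$.

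Take $\varepsilon=k^{-C_0-1}$. We have $\int Fw\,d\mu=0$ and $\int w\,d\mu=1-o(1)$. Hence $\int Fw\,d\nu=o(1)$ and $\int w\,d\nu=1-o(1)$. As $F\ge0$, some atom of $\nu$ has $F=o(1)$, and by Lemma~\ref{lem:finite}(a) it rounds to a satisfying assignment. We can try every atom. Finally, the learner runs in time $k^{C_1}$ with $C_1$ independent of $d$, so any $d\ge C_1$ supplies enough samples.
\end{proof}

\subsection{From lattices to a sparse linear system}

Let $\TT=\RR/\ZZ$. For a vector over $\TT$, let $\|\cdot\|$ denote the largest distance of a coordinate from $0$. The LWE problem with modulus $2^r$ and noise $\alpha$ presents polynomially many pairs $(a_j,b_j)$, with $a_j$ independent and uniform in $(\ZZ/2^r)^r$, and asks to distinguish two cases.
\begin{itemize}
\item \emph{Planted}: $b_j=2^{-r}\langle a_j,s\rangle+e_j\in\TT$, where $s\in(\ZZ/2^r)^r$ is uniform and the $e_j\sim\cN(0,\alpha^2)$ are independent.
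\item \emph{Null}: the $b_j$ are independent and uniform in $\TT$.
\end{itemize}

\begin{theorem}[{\cite{Regev,Peikert,MP}; see \cite[Section~2]{BLPRS}}]\label{thm:lwe}
Let $\alpha=r^{-c}$ with $c\ge1$ constant. There is a classical randomized polynomial-time reduction from $\mathrm{GapSVP}_{\poly(r)/\alpha}$ in dimension $r$ to distinguishing these two cases with constant advantage.
\end{theorem}

For the rest of Section~\ref{sec:hard}, $d\ge3$ is fixed and $r\to\infty$. We take $3r^2$ pairs. The reduction draws uniform vectors $h,a_j'\in\{0,1\}^r$ and sets $b_j'=b_j+\frac12\langle a'_j,h\rangle$. The samples will be built without any further use of $h$. \emph{In the null case they are therefore independent of $h$.} In the planted case, recovering the signal will give information about $h$.

Write $a_{ji}=\sum_{t=0}^{r-1}a_{jit}2^t$ in binary, and consider the following system over $\TT$:
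\begin{gather}
2x_{i,t}-x_{i,t+1}=0\quad(0\le t<r-1),\qquad 2x_{i,r-1}=0,\qquad 2x_i'=0,\label{eq:double}\\
\sum_{i,t}a_{jit}\,x_{i,t}+\sum_ia'_{ji}\,x_i'=b_j'.\label{eq:rows}
\end{gather}
In the planted case, $x_{i,t}=2^{t-r}s_i$ and $x_i'=h_i/2$ solve it up to the errors $e_j$.

We make the system sparse in two steps. First write $2x$ as $x+x$, and introduce unknowns for the partial sums in \eqref{eq:rows}, so that every equation has two or three terms. (With high probability each equation \eqref{eq:rows} has at least two terms.) Then replace each occurrence of an unknown by a private copy, joined to the original by its own chain of $d$ equations of the form $y-y'=0$. Call the result $Ax=\beta$, with $x\in\TT^N$, and number the unknowns so that $x'_1,\dots,x'_r$ come first. The matrix $A$ has $O(dr^4)$ rows and columns, and its entries are $0,\pm1$.

\begin{lemma}\label{lem:system}
With high probability the following hold.
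\begin{enumerate}
\item[(a)] Every minor of $A$ of order at most $d$ is $0$ or $\pm1$.
\item[(b)] $\|v\|\le O(dr^6)\,\|Av\|$ for all $v\in\TT^N$.
\item[(c)] In the planted case there is $x\in\TT^N$ with $\|Ax-\beta\|\le r\alpha$ and $x_i=h_i/2$ for $i\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A cycle in the incidence graph of rows and columns traverses a whole chain and at least one more row. Any $d$ rows therefore span a forest. A forest has at most one perfect matching, so the expansion of the minor has at most one nonzero term.

(b) The exact solutions of \eqref{eq:double} form a group isomorphic to $(\ZZ/2^r)^r\times(\ZZ/2)^r$. The left sides of \eqref{eq:rows} are independent uniform characters of this group. At a fixed nonzero element, a uniform character is uniform on a cyclic subgroup of $\TT$ of even order, so it has size at least $1/4$ with probability at least $1/2$. Except with probability $2^{r^2+r-3r^2}$, every nonzero element thus gives some left side of size at least $1/4$.

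Suppose that all left sides of \eqref{eq:double} and \eqref{eq:rows} have size at most $\delta$ at a vector $v$. Then $v$ is within $\delta$ of an exact solution $y$ of \eqref{eq:double}. Indeed, $v_{i,r-1}$ and $v'_i$ are within $\delta/2$ of $\{0,\frac12\}$. If $v_{i,t+1}$ is within $\delta$ of $y_{i,t+1}$, then $2v_{i,t}$ is within $2\delta$ of it, so $v_{i,t}$ is within $\delta$ of one of its two halves.

At $y$, the left sides of \eqref{eq:rows} have size at most $(r^2+r+1)\delta$. If this is less than $1/4$, then $y=0$ and $\|v\|\le\delta$. Otherwise $\|v\|\le1/2=O(r^2\delta)$. To pass to $A$, note that each original equation is a signed sum of $O(dr^2)$ rows of $A$. Also, each new unknown equals a sum of $O(r^2)$ original ones, up to $O(dr^2)$ rows. This proves (b).

(c) Extend the planted solution to the partial sums and the copies. With high probability all $|e_j|\le r\alpha$.
\end{proof}

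\subsection{From the linear system to a spectrum}

We now make the unknowns into phases of Fourier coefficients. The frequencies are chosen so that the bispectrum sees each row of $A$, while invariants of degree at most $d$ see only short integer combinations of rows.

Let $R=r^{5d}$, $L=dR$ and $P=2L+1$, and draw $\omega$ uniformly from $\{1,\dots,R\}^N$. Let $\mathcal U\subset\ZZ^N$ consist of the standard basis vectors and, for each row of $A$ with three terms, the vector formed by its first two terms. For an integer $k\ge0$ put
\[
C(k)=\big\{\lfloor k/2^t\rfloor,\ 2\lfloor k/2^{t+1}\rfloor\ :\ t\ge0\big\}\setminus\{0\}.
\]
For $k\ge1$ this set contains $1$ and $k$, and each of its elements other than $1$ is a sum of two smaller elements, possibly equal. Define the \emph{public} and \emph{secret} frequencies by
\[
S_0=C(L)\cup\bigcup_{\text{rows }\mathbf a\text{ of }A}C(|\mathbf a\cdot\omega|),\qquad S_1=\{|u\cdot\omega|:u\in\mathcal U\},
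\]
and let $S=S_0\cup S_1\subset\{1,\dots,L\}$. For $k\in S_1$ let $u_k\in\pm\mathcal U$ satisfy $u_k\cdot\omega=k$. For $k\in S_0$ let $u_k=0$. The first part of the next lemma shows that this is unambiguous.

\begin{lemma}\label{lem:relations}
With high probability the following hold.
\begin{enumerate}
\item[(a)] The numbers $|u\cdot\omega|$, $u\in\mathcal U$, are distinct, nonzero and outside $S_0$. Also $\mathbf a\cdot\omega\ne0$ for every row $\mathbf a$.
\item[(b)] If $\sum_l\pm k_l\equiv0\pmod P$ is a signed sum of at most $d$ elements of $S$, then $\sum_l\pm u_{k_l}$ is a combination of at most $d$ rows of $A$ with integer coefficients of size at most $2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Before drawing $\omega$, index each frequency by an element of $\mathcal U$ or by a position in one of the sets $C(\cdot)$. There are $O(dr^4\log P)$ indices. Fix a signed sum of at most $d$ of them. Its public terms are functions of $A'\omega$, where $A'$ consists of the at most $d$ rows that they refer to. Its secret terms add up to $c\cdot\omega$, where $c$ is a signed sum of elements of $\mathcal U$, so $\|c\|_1\le2d$.

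Suppose that $c$ is not in the row space of $A'$. By Lemma~\ref{lem:system}(a) and Cramer's rule, $\ker A'$ is spanned by vectors with entries $0,\pm1$ and at most $d+1$ nonzero entries. Choose such a vector $v$ with $c\cdot v\ne0$. Along a line $\omega+\ZZ v$ the public terms are constant, while $c\cdot\omega$ moves in nonzero steps of size at most $2d$. Since $2dR<P$, at most one point of the line inside $\{1,\dots,R\}^N$ satisfies the congruence. At most $(d+1)R^{N-1}$ lines meet this box, so the congruence has probability at most $(d+1)/R$.

There are $O(dr^4\log P)^d=o(R)$ signed sums. With high probability, then, every one that vanishes modulo $P$ has $c$ in the row space of its own $A'$. Cramer's rule and Lemma~\ref{lem:system}(a) give integer coefficients of size at most $\|c\|_1$, which proves (b).

The elements of $\mathcal U$ are nonzero and distinct up to sign, and none is a multiple of a row, because the copies are private. Applying the last paragraph to sums of one or two terms gives the first claim of (a). Each event $\mathbf a\cdot\omega=0$ has probability at most $1/R$, which gives the second.
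\end{proof}

In the planted case, let $x$ be as in Lemma~\ref{lem:system}(c). Given complex weights $w_k$ chosen by the reduction, with $P^{-3}\le|w_k|\le1$, define $\zeta\in\CC^L$ by
\begin{equation}\label{eq:zeta}
\zeta_k=w_k\,e^{2\pi i\,u_k\cdot x}\quad(k\in S),\qquad \zeta_k=0\quad(k\notin S).
\end{equation}
The circle acts by $\zeta_k\mapsto e^{2\pi ik\phi}\zeta_k$. The \emph{frequency} of a monomial is computed by giving $\zeta_k$ frequency $k$ and $\bar\zeta_k$ frequency $-k$. A \emph{triple} is a tuple $(k,l,k+l)$ of elements of $S$.

\begin{lemma}\label{lem:spectrum}
Assume the conclusions of Lemmas~\ref{lem:system} and~\ref{lem:relations}, and let $r$ be large.
\begin{enumerate}
\item[(a)] If $\tau\in\TT^S$ satisfies $\|\tau_k+\tau_l-\tau_{k+l}\|\le\delta$ for all triples, then $\|\tau_k-k\tau_1\|\le P^2\delta$ for all $k\in S$. Moreover, the triples connect every element of $S$ to $1$.
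\item[(b)] Every monomial in $\zeta,\bar\zeta$ of degree at most $d$ and frequency divisible by $P$ can be computed from $A,\beta,\omega,w$ in polynomial time, with error $O(d^2r\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Subtracting $k\tau_1$ from $\tau_k$, we may assume $\tau_1=0$. By induction, $\|\tau_k\|\le(k-1)\delta$ for $k\in S_0$. Put $\tau_{-k}=-\tau_k$ and $v_i=\tau_{\omega_i}$. For each row $\mathbf a$, one or two triples give $\|\mathbf a\cdot v-\tau_{\mathbf a\cdot\omega}\|\le2\delta$. Since $|\mathbf a\cdot\omega|\in S_0$, we get $\|Av\|\le P\delta$. Lemma~\ref{lem:system}(b) then gives $\|v\|\le O(dr^6)P\delta\le P^2\delta/3$. Each remaining secret frequency forms a triple with two of the $\omega_i$, so the bound follows. Every unknown occurs in some row, so the triples just used connect all of $S$ to $1$.

(b) A monomial involving a frequency outside $S$ is zero. Any other is a known product of weights times $e^{2\pi i\,c\cdot x}$. By Lemma~\ref{lem:relations}(b), $c=\sum\lambda_{\mathbf a}\mathbf a$ for integers with $\sum|\lambda_{\mathbf a}|\le2d^2$, and these can be found by exhaustive search. Then $c\cdot x$ is within $2d^2r\alpha$ of $\sum\lambda_{\mathbf a}\beta_{\mathbf a}$.
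\end{proof}

In each application below $p\ge P$. Taking $2\pi\tau_k=\arg(\zeta_k'/\zeta_k)$ in part (a) gives the following consequence.
\begin{itemize}
\item[$(\ast)$] If $|\zeta_k'|^2\approx|\zeta_k|^2$ for all $k$, and $\zeta'_k\zeta'_l\bar\zeta'_{k+l}\approx\zeta_k\zeta_l\bar\zeta_{k+l}$ for all triples, then there is $\phi$ with $\zeta'_k\approx e^{2\pi ik\phi}\zeta_k$ for all $k$.
\end{itemize}

\subsection{Multi-reference alignment}

\begin{proof}[Proof of Theorem~\ref{thm:lattice} for MRA]
Let $p=P$. The Fourier transform identifies the vectors of mean zero in $\RR^p$ isometrically with $\CC^L$, and $\ZZ/p$ acts as the subgroup $\phi\in\frac1p\ZZ$ of the circle. Take weights $r^{-1/2}$ at $\omega_1,\dots,\omega_r$ and $1/P$ on the rest of $S$, rescaled by a factor $1-o(1)$ to have norm $1$. Let $\theta$ be given by \eqref{eq:zeta}. Let $\theta_h$ be the unit vector with coefficient $(-1)^{h_i}r^{-1/2}$ at $\omega_i$ for $i\le r$, and $0$ elsewhere. Then $\|\theta-\theta_h\|=o(1)$.

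We check that $\theta$ is stable. The mean, the $|\zeta_k|^2$ and the triple products are invariants of degree at most $3$. So a competitor has mean $\approx0$ and satisfies the conclusion of $(\ast)$. The monomial $\zeta_L^2\zeta_1$ has frequency $p$, so it is also invariant, and it gives $e^{2\pi ip\phi}\approx1$. We may thus take $\phi\in\frac1p\ZZ$, as required.

The entries of $T_1(\theta),\dots,T_d(\theta)$ are explicit linear combinations of the monomials in Lemma~\ref{lem:spectrum}(b). For a suitable $\alpha=p^{-O(d)}=r^{-O(d^2)}$, we can therefore compute these tensors within $p^{-d-1}$. Use Lemma~\ref{lem:simulate} to generate $p^d$ samples at $\sigma=p$, and run the recovery algorithm for $t(p)$ steps. Answer ``planted'' if it returns a unit vector $\hat\theta$ with
\begin{equation}\label{eq:test}
\max_g\langle\hat\theta,g\cdot\theta_h\rangle\ge1/20 .
\end{equation}

In the planted case this happens with probability at least $1/2-o(1)$. In the null case the same formulas are applied to $\beta$, and $\hat\theta$ is independent of $h$. For fixed $g$, the inner product has the form $r^{-1/2}\sum_i(-1)^{h_i}c_i$ with $\sum_ic_i^2\le1$. By Hoeffding's inequality, \eqref{eq:test} then has probability at most $p\,e^{-r/800}=o(1)$. Since $p=r^{O(d)}$, Theorem~\ref{thm:lwe} completes the proof.
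\end{proof}

\subsection{Cryo-EM}

\begin{proof}[Proof of Theorem~\ref{thm:lattice} for cryo-EM]
Let $X,Y,Z$ be the coordinate functions on $S^2$, and let $e_k=(X+iY)^k/\|(X+iY)^k\|$, a spherical harmonic of degree $k$. Use the same $\zeta$ as for MRA. The molecule $\theta$ has the shells
\[
Z/P,\qquad (Z^2-\tfrac13)/P,\qquad \operatorname{Re}f_k,\ \operatorname{Im}f_k\quad(k\in S),\qquad\text{where }f_k=\zeta_ke_k,
\]
all rescaled by a known factor $1-o(1)$ so that $\|\theta\|=1$. The band limit is $L$, and the dimension satisfies $P\le p\le P^4$.

\emph{Simulation.} The map $\zeta\mapsto\theta$ is affine, and it carries the circle action to rotation about the $Z$-axis. Each entry of $T_j(\theta)$ is therefore a circle-invariant polynomial of degree at most $j$ in $\zeta,\bar\zeta$, that is, a combination of monomials of frequency $0$. Its coefficients have size $p^{O(d)}$. They are integrals of band-limited functions on $\SO(3)$, so quadrature computes them in time $p^{O(d)}$. The reduction now runs as for MRA. In \eqref{eq:test}, $\theta_h$ keeps only the shells of $\omega_1,\dots,\omega_r$, and $g$ ranges over a sufficiently fine net of $\mathrm O(3)$ of size $p^{O(1)}$.

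\emph{Stability.} Let $\theta'$ be a competitor. The projected moments give access to two kinds of quantities, with polynomial loss of accuracy. First, at two points of the equator at angle $\vartheta$, the second moment of two shells $f,f^*$ is
\[
\sum_\ell\langle f^{(\ell)},f^{*(\ell)}\rangle P_\ell(\cos\vartheta),
\]
where $f^{(\ell)}$ is the component of degree $\ell$ and $P_\ell$ is the Legendre polynomial \cite{Kam}. By orthogonality this gives each $\langle f^{(\ell)},f^{*(\ell)}\rangle$. Second, the third moment of three shells at a single point is the integral of their product over $S^2$.

The first kind shows that each shell of $\theta'$ is $\approx$ a harmonic of the same degree as the corresponding shell of $\theta$. Since $1\in S_0$, three shells of $\theta$ are multiples of $X,Y,Z$ of size $p^{-O(1)}$. Comparing Gram matrices and applying an element of $\mathrm O(3)$, we may assume that these three shells of $\theta'$ are $\approx$ those of $\theta$. Their pairwise products span the quadratic forms, so triple integrals show the same for the shell $(Z^2-\frac13)/P$. If $f'_k$ is the counterpart of $f_k$ in $\theta'$, it follows that
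\[
\int|f'_k|^2\approx\int|f_k|^2,\qquad \int Z^2|f_k'|^2\approx\int Z^2|f_k|^2,\qquad \int (f_k')^2\approx\int f_k^2=0 .
\]

On harmonics of degree $k$, the form $\int Z^2|f|^2$ is diagonal in the basis $Y_{km}$, with entries
\[
\frac{2k(k+1)-2m^2-1}{(2k-1)(2k+3)} .
\]
The minimum is attained at $m=\pm k$, with a gap of $2/(2k+3)$ to the next value. Since $f_k$ attains it, $f'_k\approx a_ke_k+b_k\bar e_k$ for some $a_k,b_k\in\CC$. We have $|a_k|^2+|b_k|^2\approx|\zeta_k|^2$ and $a_kb_k\approx0$. So either $b_k\approx0$, in which case we call $k$ positive, or $a_k\approx0$, in which case we call it negative.

For a triple,
\[
\int f_kf_l\bar f_{k+l}=\kappa_{kl}\,\zeta_k\zeta_l\bar\zeta_{k+l},\qquad
\kappa_{kl}=\frac{\|(X+iY)^{k+l}\|}{\|(X+iY)^k\|\,\|(X+iY)^l\|}\ge\frac1P,
\]
because $\|(X+iY)^k\|^2=\int_0^1(1-z^2)^k\,dz$ lies between $1/(k+1)$ and $1$. The corresponding integral for $\theta'$ is $\approx0$ unless $k,l,k+l$ are all positive or all negative, as one sees by integrating over the longitude. Frequency $1$ is positive and the triples connect $S$, so every frequency is positive. Hence $\zeta'=(a_k)$ satisfies the hypotheses of $(\ast)$, and $\theta'$ is $\approx$ a rotation of $\theta$ about the $Z$-axis.
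\end{proof}

\subsection{Groups that are not semisimple}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(b)]
The group $G$ has a surjective homomorphism onto the circle. Let $V$ be $\CC^S$ together with enough trivial summands to make $p=P$. Draw a uniform unit vector in $V$, use its coordinates in $\CC^S$ as the weights in \eqref{eq:zeta}, and keep its trivial coordinates. The resulting $\theta$ is uniform on the sphere, whatever $x$ is. With high probability all $|w_k|\ge p^{-2}$. In that case $\theta$ is stable, by $(\ast)$ and because the trivial coordinates are linear invariants.

Simulate the samples as before, with $d$ so large that the algorithm runs in time $p^d$ at $\sigma=p$ and $\varepsilon=p^{-3}$. Answer ``planted'' if, for some $\phi\in p^{-4}\ZZ$, the number $\operatorname{Re}(e^{2\pi i\omega_j\phi}\,\hat\theta_{\omega_j}\bar w_{\omega_j})$ has sign $(-1)^{h_j}$ for all $j\le r$. This has probability at least $0.9-o(1)$ in the planted case, and at most $p^42^{-r}$ in the null case. By Theorem~\ref{thm:lwe}, this contradicts (L).
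\end{proof}

\section{Proofs for Section~\ref{sec:results}: algorithmic results}\label{sec:alg}

\subsection{Multi-reference alignment}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $\zeta_k$, $k\in\ZZ/p$, be the Fourier coefficients of $\theta$, and let $\tau=(\varepsilon/p)^C$ with $C$ large. Estimate the moments, and hence all invariant monomials, of degree at most $2d$ within $\tau^{2d+2}$. Let $S$ be the set of frequencies whose estimated modulus is at least $\tau$. The phase of each such monomial supported on $S$ is then known within $O_d(\tau)$.

Greedily choose a maximal $S'\subset S$ in which no nonempty signed sum of at most $2d$ distinct elements vanishes. Its $d$-element subsets have distinct sums, so $|S'|\le dp^{1/d}$. By maximality, each $k\in S\setminus S'$ is a signed sum of fewer than $2d$ elements of $S'$. The corresponding monomial determines the phase of $\zeta_k$ from the phases on $S'$.

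Try all phases on $S'$ from a grid of mesh $\tau$. For each choice, fill in the rest of $S$, put zero outside $S$, and project onto the unit ball of $\RR^p$. Some candidate is within $O_d(\tau\sqrt p)$ of $\theta$. Hence the candidate that best fits the three estimated moments has $\Delta=O_d(\tau\sqrt p)$, and by stability it is within $\varepsilon$ of the orbit. (The constant depending on $d$ is absorbed by decreasing $\tau$ by a constant factor.)
\end{proof}

\subsection{Covariants at a random signal}

From now on $G$ is compact, connected and semisimple, and constants may depend on $G$. \emph{Polynomially bounded} means at most $p^C$. A \emph{covariant} is an equivariant polynomial map from $V$ to a complex representation. Polynomial maps of bounded degree carry the Euclidean norm of their coefficient tensors.

We show that covariants of bounded degree, evaluated at $\theta$, span many representations. For finite groups, the link between such spanning and generic recovery is developed by Blum-Smith and Derksen \cite{BD}. We need a version with polynomial control of the coefficients.

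Passing to a finite cover, write $G=G_1\times\dots\times G_s$ with simply connected simple factors. Let $Z$ be the center and $m=\dim G$. For an irreducible unitary representation $U$, let $L_i(U)$ be the largest coefficient of its highest weight on the fundamental weights of $G_i$. Note that $L_i(U)<\dim U$. Put
\[
\delta_i(g)=\|\operatorname{Ad}g_i-1\|,\qquad \rho_U(g)=\max_iL_i(U)\,\delta_i(g).
\]
The quantity $\delta_i(g)$ is comparable to the distance from $g_i$ to the center of $G_i$. So for each $g$ there is $z\in Z$ such that
\begin{equation}\label{eq:lip}
\|(z^{-1}g)|_U-1\|\le C\rho_U(g)\qquad\text{for every }U.
\end{equation}

\begin{lemma}\label{lem:char}
Let $U$ be irreducible, with character $\chi$ and dimension $D$. Then $|\chi(g)|/D\le m/\rho_U(g)$. For every $\delta>0$ there is $c>0$, independent of $U$, such that $|\chi(g)|/D\le1-c$ whenever $\rho_U(g)\ge\delta$.
\end{lemma}

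\begin{proof}
Normalized characters multiply over the factors and have modulus at most $1$, so we may assume that $G$ is simple and $U$ is nontrivial. Let $\lambda$ be the highest weight, and let $\varpi$ be a fundamental weight whose coefficient is $L=L_1(U)$. Conjugate $g$ into the maximal torus and choose a root $\alpha$ with $|e^\alpha(g)-1|=\delta_1(g)$.

The Lie algebra acts faithfully on $V_\varpi$, so $V_\varpi$ has two weights $\mu$ and $\mu+\alpha$. The ring $\bigoplus_\nu V_\nu$ with the Cartan product is a domain. Multiplication by a weight vector of $V_\varpi$ therefore embeds $V_{\lambda-\varpi}$ in $V_\lambda$ and shifts its weights. With $D'=\dim V_{\lambda-\varpi}$, this gives
\[
\chi=e^\mu\chi_{\lambda-\varpi}+R=e^{\mu+\alpha}\chi_{\lambda-\varpi}+R',
\]
where $R$ and $R'$ are each a sum of $D-D'$ characters of the torus. Hence $(1-e^\alpha)\chi=R'-e^\alpha R$, and $\delta_1(g)|\chi(g)|\le2(D-D')$. In Weyl's dimension formula, each of the at most $m/2$ factors of $D'/D$ is at least $1-1/(L+1)$. So $2(D-D')\le mD/L$, which is the first claim.

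For $L\le2m$ there are finitely many $U$, and $|\chi|<D$ off the center, so the second claim follows by compactness. For $L>2m$, put
\[
s(g)=\min_{|u|=1}D^{-1/2}\|g|_U-u\|_{\mathrm{HS}}=(2-2|\chi(g)|/D)^{1/2},
\]
so that $s(g^j)\le j\,s(g)$. If $L\delta_1(g)\ge\delta$, some $j\le1+\pi m/\delta$ satisfies $L|e^\alpha(g)^j-1|\ge2m$. The first claim gives $s(g^j)\ge1$, and so $s(g)\ge1/j$.
\end{proof}

Fix an orthogonal decomposition $V\otimes\CC=\bigoplus_jV_j$ into irreducibles. Given a threshold $D_0$, call $V_j$ \emph{large} if $\dim V_j\ge D_0$. Let $L_i$ be the maximum of $L_i(V_j)$ over the large summands, and let $H$ be the kernel of the action on their sum.

\begin{lemma}\label{lem:span}
For every $B\ge1$ there are $D_0$ and $E$, independent of $V$, such that the following holds with probability at least $0.99$. For every irreducible representation $U$ of $G/H$ with $L_i(U)\le BL_i$ for all $i$, and every unit vector $b\in U$, there is a covariant $F:V\to U$ of degree at most $E$ and polynomially bounded norm with $F(\theta)=b$.
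\end{lemma}

\begin{proof}
We may assume that there is a large summand. Let $\delta>0$ be a small constant depending on $B$, chosen below. Let $\theta_j$ be the component of $\theta$ in $V_j$, and let $k_j(v)=\langle\theta_j,v\rangle/\|\theta_j\|^2$, which is linear in $v$. Then $|k_j(g\theta)|\le1$. With probability $0.999$, all $\|\theta_j\|^{-1}$ are polynomially bounded.

\emph{A peak function.} For each $i$ with $L_i>0$, choose a large summand attaining $L_i$, and let $J$ be the set of chosen indices. Fix $j\in J$, with character $\chi$ and dimension $D$. As $k_j(g\theta)$ is unchanged by scaling $\theta$, we may compute it with a standard Gaussian $\theta$. Then $\langle\theta_j,g\theta_j\rangle$ is a Gaussian quadratic form with mean $\chi(g)$, whose matrix has operator norm at most $1$ and Hilbert--Schmidt norm at most $\sqrt D$. The map $g\mapsto g|_{V_j}$ is $O(D)$-Lipschitz. The Hanson--Wright inequality and a net of $G$ of size $D^{O(1)}$ therefore give
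\[
\sup_g\big|k_j(g\theta)-\chi(g)/D\big|\le D^{-1/4},
\]
with probability tending to $1$ as $D_0\to\infty$. Since $\rho_{V_j}\le2D$, Lemma~\ref{lem:char} shows that for large $D_0$ there is $c>0$ with $|k_j(g\theta)|\le(1+\rho_{V_j}(g))^{-c}$ whenever $\rho_{V_j}(g)\ge\delta$.

Put $\rho(g)=\max_iL_i\delta_i(g)=\max_{j\in J}\rho_{V_j}(g)$, and let $\varphi=\prod_{j\in J}|k_j|^2$, a polynomial on $V$. By the last bound and \eqref{eq:lip},
\[
\varphi(g\theta)\le(1+\rho(g))^{-c}\ \text{ if }\rho(g)\ge\delta,\qquad \varphi(g\theta)\ge1-C\rho(g)\ \text{ for all }g.
\]
Let $v_0=\prod_{L_i>0}L_i^{-\dim G_i}\ge p^{-m}$. The set $\{\rho\le t\}$ has measure $\Omega(t^mv_0)$ for $t\le1$ and $O(t^mv_0)$ for $t\ge1$. For large integers $e$ it follows that
\[
I_e:=\int\varphi(g\theta)^e\,dg=\Omega(e^{-m}v_0),\qquad \int_{\rho\ge\delta}\varphi(g\theta)^e\,dg=O\big((1+\delta)^{-ce/2}v_0\big).
\]
Fix a constant $e$ for which the probability measure $d\pi=I_e^{-1}\varphi(g\theta)^e\,dg$ gives mass at least $0.9$ to $\{\rho<\delta\}$.

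\emph{The covariant.} The center acts on $U$ by a character trivial on $Z\cap H$. This character is a product of at most $|Z|$ central characters of large summands. Let $\kappa$ be the product of the corresponding forms $k_j$. Then $\psi(g)=\kappa(g\theta)\,g^{-1}|_U$ is invariant under $Z$ and has norm at most $1$. By \eqref{eq:lip}, $\|\psi(g)-1\|\le C'B\rho(g)$, where $C'$ depends only on $G$. Choose $\delta=1/(4C'B)$. The operator $M=\int\psi\,d\pi$ then satisfies $\|M-1\|\le1/4+2/10<1/2$. Define
\[
F(v)=I_e^{-1}\int\varphi(gv)^e\,\kappa(gv)\;g^{-1}M^{-1}b\;dg .
\]
This is a covariant of bounded degree and polynomially bounded norm, and $F(\theta)=MM^{-1}b=b$.
\end{proof}

The next identity plays the role of frequency marching. It reaches all frequencies in one linear step, so errors do not compound.

\begin{proposition}\label{prop:identity}
There are $D_1$ and $E$ such that, with probability at least $0.99$, every $\theta'$ in the orbit of $\theta$ satisfies an identity
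\begin{equation}\label{eq:identity}
g\theta'-\theta'=\sum_l\big\langle a_l,\,F_l(g\theta')-F_l(\theta')\big\rangle\,Q_l(g\theta')\qquad\text{for all }g\in G.
\end{equation}
Here the $a_l$ are unit vectors, the $F_l$ are covariants into irreducible representations of dimension at most $D_1$, and the $Q_l:V\to V\otimes\CC$ are polynomial maps. All degrees are at most $E$. The norms and the number of terms are polynomially bounded.
\end{proposition}

\begin{proof}
An identity for $\theta$ gives one for $h\theta$, on replacing $g$ by $h^{-1}gh$ and applying $h$. So take $\theta'=\theta$, and treat each summand $V_j$ separately. If $V_j$ is not large, take $F_l$ to be the projection onto $V_j$, with constant $Q_l$.

Suppose that $V_j$ is large, with highest weight $\lambda$. The group $G$ has finitely many closed normal subgroups $H$, and for each the monoid of dominant weights of $G/H$ is finitely generated. So $\lambda=\mu_1+\dots+\mu_t$ with $t=O(p)$, where the $V_{\mu_l}$ are representations of $G/H$ of bounded dimension. Embed $V_j$ isometrically in $V_{\mu_1}\otimes\dots\otimes V_{\mu_t}$. For a unit vector $a\in V_j$,
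\[
\langle a,(g-1)\theta_j\rangle=\sum_{l=1}^t\big\langle a,\big(g^{\otimes(l-1)}\otimes(g-1)\otimes1^{\otimes(t-l)}\big)\theta_j\big\rangle
=\sum_{l,\alpha,\beta}f_{l\alpha\beta}(g)\,\langle b_\alpha,gb_\beta-b_\beta\rangle .
\]
Here $(b_\alpha)$ is an orthonormal basis of $V_{\mu_l}$. Each $f_{l\alpha\beta}$ is bounded by $1$ and is a combination of matrix entries of $V_{\mu_1}\otimes\dots\otimes V_{\mu_{l-1}}$.

Let $h_i$ be the sum of the positive coroots of $G_i$. If $U$ is $V_{\mu_l}$ or an irreducible constituent of this partial product, with highest weight $\nu$, then
\[
L_i(U)\le\langle\nu,h_i\rangle\le\langle\lambda,h_i\rangle\le BL_i,
\]
where $B$ depends only on $G$. Apply Lemma~\ref{lem:span} with this $B$. For each such $U$ and unit $b\in U$, it gives $gb=F(g\theta)$. In particular $gb_\beta-b_\beta=F(g\theta)-F(\theta)$.

The number and the dimensions of these $U$ are polynomially bounded. By Schur orthogonality, $f_{l\alpha\beta}$ is a combination of their matrix entries with polynomially bounded coefficients. It is therefore a polynomial in $g\theta$ of degree at most $E$ and polynomially bounded norm. Letting $a$ range over an orthonormal basis gives \eqref{eq:identity}.
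\end{proof}

\subsection{The algorithm for semisimple groups}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(a)]
Assume the conclusion of Proposition~\ref{prop:identity}. Estimate the moments up to a sufficiently large constant order $d$ within $\gamma=(\varepsilon/p)^{C_1}$, where $C_1$ is chosen last. In this proof $\approx$ denotes an error of at most $p^C\gamma^c$, with $C,c>0$ independent of $C_1$.

\emph{Step 1: compress to bounded dimension.} For each of the finitely many irreducible $U$ of dimension at most $D_1$, compute an orthonormal basis of the covariants $V\to U$ of degree at most $E$. They form the kernel of a Casimir operator of polynomial size. Its nonzero eigenvalues are bounded away from $0$, so the computation is numerically stable.

The Hermitian form $F\mapsto\|F(\theta)\|^2$ has rank at most $\dim U$. Its entries are values of invariants, so we can estimate it. Keep the top $\dim U$ unit eigenvectors of the estimate, or all of them if there are fewer. Any unit covariant $F$ orthogonal to these has $\|F(g\theta)\|=\|F(\theta)\|\approx0$ for all $g$.

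Stack the covariants that were kept into a single covariant $\Phi:V\to W$. Then $W$ is one of finitely many representations, and $\|\Phi(\theta)\|=O(1)$. On the orbit of $\theta$, each $F_l$ in \eqref{eq:identity} is $\approx$ a combination of blocks of $\Phi$ with polynomially bounded coefficients.

\emph{Step 2: solve the compressed problem.} Let $f$ be a fixed list of generators for the real invariants of $W$. They separate orbits, as $G$ is compact. The semialgebraic \L ojasiewicz inequality thus gives $d_G(w,w')\le C\|f(w)-f(w')\|^c$ on any fixed ball. The polynomials $f\circ\Phi$ are invariants of bounded degree, so we can estimate $f(\Phi(\theta))$. Search a grid of mesh $\gamma$ for the point $w\in W$ that fits best. This takes $\gamma^{-O(1)}$ operations, and $w\approx\Phi(\theta')$ for some $\theta'$ in the orbit of $\theta$.

\emph{Step 3: lift by regression.} For each coordinate $i$, consider the polynomials
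\[
R(v)=v_i-t-\sum_jq_j(v)\,(\Phi_j(v)-w_j),\qquad t\in\CC,\quad\deg q_j\le E,
\]
where $j$ ranges over the coordinates of $W$. Let $z$ be the vector consisting of $t$ and the coefficients of the $q_j$. By \eqref{eq:identity} and the first two steps, some polynomially bounded $z$ has $\sup_g|R(g\theta')|^2\le p^C\lambda$, where $\lambda=\gamma^{c}$ for a constant $0<c\le1/2$.

The moments give an estimate of $\EE_g|R(g\theta')|^2$ that is quadratic in $z$. Its error is at most $p^C\gamma(1+\|z\|^2)\le\frac\lambda2(1+\|z\|^2)$. Minimize this estimate plus $\lambda\|z\|^2$, which amounts to solving a linear system. Comparing with the vector $z$ above, we see that the minimizer satisfies
\[
\EE_g|R(g\theta')|^2+\tfrac\lambda2\|z\|^2\le p^{C}\lambda .
\]

The function $g\mapsto R(g\theta')$ lies in the span of the matrix entries of irreducible representations with highest weights of size $O(p)$. This translation-invariant space has polynomially bounded dimension, and on it the supremum norm is at most the square root of the dimension times the $L^2$ norm. Hence $R(\theta')\approx0$. Since $\Phi(\theta')\approx w$ and $\|z\|$ is polynomially bounded, $t\approx\theta'_i$.

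Output $\hat\theta_i=\operatorname{Re}t$. The same $\theta'$ serves for every $i$, so $\|\hat\theta-\theta'\|\le p^C\gamma^c\le\varepsilon$ once $C_1$ is large. The moment estimates use $(p/\varepsilon)^{O(1)}\sigma^{2d}$ samples and operations, and the three steps use $(p/\varepsilon)^{O(1)}$ operations.
\end{proof}

\end{document}
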